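# Local-global compatibility at $p$ over CM fields, one embedding at a time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a CM or totally real field, and let $\tau\colon F\to\overline{\mathbf Q}_p$ be an embedding. We consider Hecke eigenclasses for $\mathrm{GL}_n/F$ whose coefficients are algebraic in the direction of $\tau$ and merely locally analytic in all other directions. We show that their Galois representations are de Rham at $\tau$, with the expected Hodge–Tate weights. There is no further hypothesis on $F$, on $p$, on slopes, or on the Galois representation. This extends to $p$-adic automorphic forms a theorem of A'Campo–Hevesi–Thorne–Whitmore on cuspidal automorphic representations, of which we also obtain a new proof.

## 1. Introduction

### 1.1. Context

Let $F$ be an imaginary CM field or a totally real field, with maximal totally real subfield $F^+$. A cuspidal, regular algebraic automorphic representation $\pi$ of $\mathrm{GL}_n(\mathbf A_F)$ and an isomorphism $\iota\colon\overline{\mathbf Q}_p\to\mathbf C$ determine a semisimple representation $r_{\pi,\iota}$ of $G_F$ [HLTT, Sch]. Its behaviour at $p$ is described by the following theorem.

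**1.1.1. Theorem** ([AHTW, Theorem 1.2.1]). *If $\pi$ has weight $\lambda$ and $v\mid p$, then $r_{\pi,\iota}|_{G_{F_v}}$ is de Rham, with $\tau$-Hodge–Tate weights $\lambda_{\iota\tau,i}+n-i$, and $\mathrm{WD}(r_{\pi,\iota}|_{G_{F_v}})^{\rm ss}\cong\iota^{-1}\mathrm{rec}^T_{F_v}(\pi_v)^{\rm ss}$.*

The representation $\pi$ contributes to the cohomology of a locally symmetric space $X_K$, with coefficients in a tensor product of algebraic representations indexed by the embeddings $\tau\colon F\to\overline{\mathbf Q}_p$. The de Rham condition also decomposes over embeddings. If $\tau$ induces the place $v$, one calls an $n$-dimensional representation $r$ *$\tau$-de Rham* when $(r\otimes_{\tau,F_v}B_{\rm dR})^{G_{F_v}}$ has dimension $n$. Then $r|_{G_{F_v}}$ is de Rham exactly when $r$ is $\tau$-de Rham for every $\tau$ inducing $v$. One expects the two decompositions to match.

Fix a large finite extension $E/\mathbf Q_p$. By an *analytic representation* of a compact $p$-adic Lie group we mean an $E$-Banach space with an action that is continuous for the operator norm. The Lie algebra then acts by bounded operators. For an open compact subgroup $K_p\le\mathrm{GL}_n(F\otimes\mathbf Q_p)$, the Lie algebra over $E$ is $\bigoplus_\tau\mathfrak g_\tau$, with $\mathfrak g_\tau=\mathfrak{gl}_n$. For dominant $\lambda\in\mathbf Z^n$, let $V_{\lambda,\tau}$ be the algebraic representation of highest weight $\lambda$, on which $K_p$ acts through $\tau$.

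**1.1.2. Definition.** A system $\psi$ of unramified Hecke eigenvalues is *classical at $\tau$, of weight $\lambda$,* if it has an eigenvector in $H^*(X_K,V_{\lambda,\tau}\otimes W)$, where $W$ is a filtered colimit of analytic representations of $K_p$ killed by $\mathfrak g_\tau$.

Such a $\psi$ has a semisimple Galois representation $r_\psi$, by [Sch] (see Lemma 5.1.1). The following statement makes precise, in this setting, the expected link between partial classicality and partial de Rham properties, studied for $\mathrm{GL}_2$ by Ding [Din].

**1.1.3. Conjecture.** *If $\psi$ is classical at $\tau$, of weight $\lambda$, then $r_\psi$ is $\tau$-de Rham and*
$$\mathrm{HT}_\tau(r_\psi)=\{\lambda_1+n-1,\ \lambda_2+n-2,\ \dots,\ \lambda_n\}.$$

In the absence of self-duality, the closest results are these.

- Theorem 1.1.1 treats cusp forms, which are classical at all embeddings at once. It was preceded by [ACC+, AC, CN, Hev], which have residual hypotheses.
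- The torsion version [AHTW, Proposition 5.2.8] gives information on classes that are classical at *all* embeddings above a place of $F^+$. It requires $p$ to split in an imaginary quadratic subfield, the other $p$-adic places to carry more than half of the degree, and a genericity condition. For cusp forms the first two conditions are arranged by base change, which is not available for $p$-adic forms. The method does not separate embeddings above the same place.
- McDonald [McD] proves triangulinity for classes of finite slope, and Ivančić–McDonald [IM] determine Sen weights in completed cohomology. Both assume that $p$ splits in an imaginary quadratic subfield and that the residual representation is irreducible and decomposed generic. Neither property implies the $\tau$-de Rham property.

### 1.2. Results of this paper

**1.2.1. Theorem.** *Conjecture 1.1.3 holds for every CM or totally real field $F$, every $n\ge1$, every prime $p$ and every embedding $\tau$.*

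A Weil–Deligne representation is not defined at a single embedding. When $\psi$ is classical at a whole place we identify it, under a condition on that place.

**1.2.2. Theorem.** *Let $\bar v$ be a $p$-adic place of $F^+$, split in $F$ if $F$ is imaginary, such that $2[F^+_{\bar v}:\mathbf Q_p]\le[F^+:\mathbf Q]$. Let $V$ be an irreducible algebraic representation of $\prod_{v\mid\bar v}\mathrm{GL}_n(F_v)$, and let $W$ be a filtered colimit of analytic representations of the prime-to-$\bar v$ part $K_p^{\bar v}$ of $K_p$. Suppose that an absolutely irreducible smooth representation $\bigotimes_{v\mid\bar v}\pi_v$ embeds in the $\psi$-eigenspace of $\varinjlim_{K_{\bar v}}H^*(X_K,V\otimes W)$. Then for $v\mid\bar v$ the representation $r_\psi|_{G_{F_v}}$ is de Rham, and*
$$\mathrm{WD}(r_\psi|_{G_{F_v}})^{\rm ss}\cong\mathrm{rec}^T_{F_v}(\pi_v)^{\rm ss}.$$

Theorem 1.1.1 follows from the case of these theorems in which $W$ is algebraic (§5.2). We do not use it in the proofs. For completed cohomology we obtain:

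**1.2.3. Corollary.**

1. *Let $v\mid p$ be any place of $F$, and let $V=\bigotimes_{\tau\mid v}V_{\lambda_\tau,\tau}$. If $\psi$ has an eigenvector, in any degree, in the cohomology $H^*(X_K,V\otimes C(K_p^v,E))$ completed at the other $p$-adic places, then $r_\psi|_{G_{F_v}}$ is de Rham, with Hodge–Tate weights $\lambda_{\tau,i}+n-i$.*
2. *Suppose that $K_p$ is pro-$p$, and that the reduction of $\psi$ does not occur in the mod $p$ cohomology of $X_K$ below degree $i$. If the $\psi$-eigenspace of $H^i(X_K,C(K_p,E))$ contains a locally analytic vector generating the $\mathfrak g_\tau$-module $V_{\lambda,\tau}^\vee$, then the conclusion of Conjecture 1.1.3 holds.*

As in [ACC+] and [AHTW], we place $X_K$ in the boundary of a Shimura variety, of dimension $d$ say, and move classes into degree $d$. We carry out each step by different means.

**1.2.4.** The vanishing theorems of [CS] and [AHTW] need a genericity condition, which a general $\psi$ need not satisfy. Instead we twist by a tame character at an auxiliary prime $\ell$. In characteristic $\ell$ this gives a Kummer sheaf of the Hasse invariant, whose two extensions across the non-ordinary locus agree. Since the ordinary locus of the minimal compactification is affine, we obtain a direct summand of the cohomology which satisfies the required vanishing and contains the boundary classes we need (§2).

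**1.2.5.** To shift degrees, we take as coefficients the sections of a homogeneous Banach bundle over polydiscs and polyannuli in the flag variety. After a twist by a character with very large derivative, the sections over a polyannulus have no cohomology for the Siegel unipotent radical. A Čech complex then moves a class from any degree into degree $d$ (§4). This uses no second $p$-adic place.

**1.2.6.** These coefficients are approximated by algebraic representations in which a block of $n$ weights at $\tau$ is fixed up to translation. Having $n$ de Rham periods in such a block is a Zariski closed condition on the rigid space of Galois representations (§3). We let analytic functions on that space act on cohomology, and conclude in §5.

### 1.3. Remarks

We do not know how to remove the conditions on $\bar v$ from Theorem 1.2.2. We do not determine the monodromy operator, and we do not prove the converse of Theorem 1.2.1.

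Several ingredients have antecedents. The affineness of the ordinary locus is exploited in [HLTT] and [CS]. The analyticity of Hecke actions is the theme of [Pan], and approximation by algebraic vectors is used to compute Sen weights in [DPS, Pan, IM]. The interpolation of a fixed number of de Rham periods is studied in [Sha]. The formalism of §4.1 is that of Waelbroeck's quotient Banach spaces.

Like [Sch], we use the endoscopic classification [Art, Mok], which is unconditional by [AGIKMS, HD].

### 1.4. Notation

The field $E$ has ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbf k$. We enlarge it freely. The cyclotomic character $\epsilon$ has Hodge–Tate weight $-1$, and $\mathrm{rec}^T$ is normalised as in [AHTW].

Put $G=\mathrm{Res}_{F/\mathbf Q}\mathrm{GL}_n$. Let $S$ be a finite set of primes containing $p$ and those ramified in $F$. Let $\mathbf T_m$ be the spherical Hecke algebra over $\mathcal O$ of $\mathrm{GL}_m/F$ away from $S$. Levels are neat, and standard maximal compact outside $S$, except as specified in §2.1. In proofs they are products of principal congruence subgroups at $S$, and pro-$p$ at $p$. We write $H_!$ for the image of $H_c$ in $H$, and $C^\bullet(\mathfrak u,-)$ for the Chevalley–Eilenberg complex.

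## 2. A vanishing theorem for Shimura varieties

In this section we construct the direct summand described in 1.2.4. The result is integral, and involves no localisation in the Hecke algebra.

### 2.1. Setup

Let $c$ be complex conjugation on $F$, and let $J$ be the standard antidiagonal alternating matrix. Put
$$\widetilde G(R)=\{g\in\mathrm{GL}_{2n}(\mathcal O_F\otimes R): {}^tgJg^c=J\}.$$
This is the restriction of scalars of $U(n,n)$ if $F$ is imaginary, and of $\mathrm{Sp}_{2n}$ otherwise. Let $P=GU$ be the Siegel parabolic, with $G$ identified with its Levi subgroup by the upper left block. The group $U$ is abelian, and
$$d:=\dim U=\dim_{\mathbf C}\widetilde X_{\widetilde K}=\dim_{\mathbf R}X_K+1.$$

Choose a prime $\ell\notin S$, split completely in $F$, with $\ell\equiv1\bmod 15$. Choose a character $\eta\colon\mathbf F_\ell^\times\to\mathcal O^\times$ whose order is $3$ or $5$ and is prime to $p$. Thus $\eta^2\not\equiv1\bmod\varpi$.

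Let $\widetilde K^\ell$ be neat, and let $\widetilde K_\ell$ be the inverse image of $P(\mathbf F_\ell)$. The character $\eta\circ N_{F/\mathbf Q}\circ\det$ of $G(\mathbf F_\ell)$ gives a local system $\mathcal L_\eta$ on $\widetilde X_{\widetilde K}$. When working with $\widetilde G$ we omit the Hecke operators at $\ell$.

Put $\Lambda=\mathcal O[[\widetilde K_p]]$. There is an exact triangle $C_c\to C\to C_\partial$ of perfect complexes of $\Lambda$-modules such that, for any $\Lambda$-module $M$, the groups
$$\mathsf H^i_?(M):=H^i(C_?\otimes_\Lambda M)$$
are the compactly supported, usual and Borel–Serre boundary cohomology of $M\otimes\mathcal L_\eta$.

The stratum of $P$ is open in the Borel–Serre boundary. We call one of its components *multiplicative* if it is represented by an element of $\widetilde G(\mathbf A^\infty)$ with trivial component at $\ell$.

### 2.2. The statement

**2.2.1. Theorem.** *There are idempotent endomorphisms $e$ of $C_c$, $C$ and $C_\partial$ in $D(\Lambda)$, commuting with the maps of the triangle and with Hecke operators, with the following properties.*

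1. *The summand $eC_c$ is represented by a bounded complex of finite free $\Lambda$-modules in degrees $\le d$, and $eC$ by one in degrees $\ge d$.*
2. *If $\partial_0$ is a union of multiplicative components, the image of $H^*_c(\partial_0,M\otimes\mathcal L_\eta)$ in $\mathsf H^*_\partial(M)$ is fixed by $e$.*

*The same holds over $\mathcal O[[\widetilde K_p^{\bar v}]]$ if the coefficients include a lattice in an algebraic representation at a place $\bar v\mid p$. In that case $e$ also commutes with Hecke operators at $\bar v$.*

### 2.3. The Hasse invariant

At level $\widetilde K^\ell\widetilde G(\mathbf Z_\ell)$, the locally symmetric space is a union of components of a PEL moduli space. Let $\mathcal Y$ be its smooth model over $W(\overline{\mathbf F}_\ell)$. By [Lan, Theorems 6.4.1.1 and 7.2.4.1], it has a minimal compactification $\mathcal Y^*$ and a smooth toroidal compactification $\mathcal Y^{\rm tor}$. We take the boundary of the latter to be a relative simple normal crossings divisor.

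Let $A$ be the semi-abelian scheme over $\mathcal Y^{\rm tor}$, with sheaf of invariant differentials $\omega$. On the special fibre, the Hasse invariant $\mathrm{Ha}$ is a section of $(\det\omega)^{\ell-1}$. Its $(\ell-1)$-th roots form an $\mathbf F_\ell^\times$-torsor over the ordinary locus. Pushing out by $\eta^{\pm1}\bmod\varpi$ gives a rank one sheaf $\mathcal K$ of $\mathbf k$-vector spaces; the sign will not matter.

**2.3.1. Lemma.** *Let $D$ be an intersection of boundary divisors in the special fibre of $\mathcal Y^{\rm tor}$, possibly the whole special fibre. Then $R\Gamma_c(D^{\rm ord},\mathcal K)\to R\Gamma(D^{\rm ord},\mathcal K)$ is an isomorphism.*

*Proof.* Let $o\colon D^{\rm ord}\to D$ be the inclusion. As $D$ is proper, it is enough to show that $Ro_*\mathcal K$ has zero stalk at each non-ordinary closed point $y$.

Let $\mathbb M_m$ be the space of tuples $(h_w)$ of $m\times m$ matrices indexed by the places $w\mid\ell$ of $F^+$, the matrices being symmetric if $F=F^+$. Put $\delta=\prod_w\det(h_w)^{[F:F^+]}$. We claim that, for some $m\le n$, there is a regular morphism $\operatorname{Spec}\widehat{\mathcal O}_{D,y}\to\mathbb M_m$ under which $\delta$ pulls back to a unit times $\mathrm{Ha}$.

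Suppose first that $y$ is not in the boundary. Let $\mathcal C\subset H^1_{\rm dR}(A)$ be the conjugate filtration, so that $\mathrm{Ha}=\det(\omega\to H^1_{\rm dR}/\mathcal C)$. Since $\mathcal C$ is horizontal, we can trivialise $H^1_{\rm dR}$ with its PEL structure near $y$ so that $\mathcal C$ is constant and the trivialisation is horizontal at $y$. Then $\omega$ defines a map to a product of Grassmannians, Lagrangian ones if $F=F^+$. It is étale at $y$, by the Kodaira–Spencer isomorphism. Choose a common complement to $\mathcal C$ and $\omega_y$, compatible with the PEL structure, and write $\omega$ as the graph of a map $(h_w)$ from $\mathcal C$ to this complement. This proves the claim with $m=n$.

At a boundary point, the charts of [Lan] show that $\widehat{\mathcal O}_{D,y}$ is formally smooth over a completed local ring of a smaller moduli space of the same type. That space parametrises the abelian part of the Raynaud extension. The Hasse invariant of $A$ is a unit times that of the abelian part, so the claim follows from the interior case.

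By regular base change, we may now replace $(D,\mathrm{Ha})$ by $(\mathbb M_m,\delta)$, and $\mathcal K$ by $\delta^*\mathcal K_0$, with $\mathcal K_0$ the Kummer sheaf on $\mathbf G_m$. Let $h$ be a point with $\delta(h)=0$. After a change of basis, some $h_w$ has zero first row. Scaling that row, and also the first column in the symmetric case, gives an action of $\mathbf G_m$ which fixes $h$ and multiplies $\delta$ by $t^2$.

By smooth base change, the pullback of $Ro_*\mathcal K$ under the action map is $\mathcal K_0^{\otimes2}\boxtimes Ro_*\mathcal K$. Its restriction to $\mathbf G_m\times\{h\}$ is constant. Since $\mathcal K_0^{\otimes 2}$ is non-trivial, the stalk at $h$ is zero. ∎

### 2.4. The proof

*Proof of Theorem 2.2.1.* The variety $Y_0=\widetilde X_{\widetilde K}$ parametrises, over the generic fibre of $\mathcal Y$, the Lagrangian subgroups of $A[\ell]$ that are free of rank $n$ over $\mathcal O_F/\ell$. Let $\mathcal Y_0^{\rm tor}\to\mathcal Y_0^*$ be the normalisations of the two compactifications in $Y_0$. Let $j\colon Y_0\to Y_0^*$ be the inclusion of geometric generic fibres.

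Over the completion of $\mathcal Y^{\rm tor}$ along its ordinary locus, the multiplicative part of $A[\ell]$ is finite flat. It defines a section of $\mathcal Y_0^{\rm tor}\to\mathcal Y^{\rm tor}$ over this completion, whose image is open and closed by normality. Let $\Omega^{\rm tor}$ be the special fibre of the image.

Along $\Omega^{\rm tor}$ the map $\mathcal Y_0^{\rm tor}\to\mathcal Y^{\rm tor}$ is étale. The Cartier dual of the multiplicative part is étale, and its determinant is the torsor of roots of $\mathrm{Ha}$. So $\mathcal L_\eta/\varpi$ extends to a lisse sheaf near $\Omega^{\rm tor}$, whose restriction to $\Omega^{\rm tor}$ is $\mathcal K$.

The map $\mathcal Y_0^{\rm tor}\to\mathcal Y_0^*$ is proper with connected fibres. Hence $\Omega^{\rm tor}$ is the inverse image of an open and closed subset $\Omega$ of the ordinary locus in the special fibre of $\mathcal Y_0^*$. Since $\det\omega$ is ample on $\mathcal Y^*_0$, the scheme $\Omega$ is affine.

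For a constructible complex $\mathcal F$ on $Y_0^*$ with finite $p$-power torsion coefficients, consider
$$R\Gamma_c(\Omega,R\Psi\mathcal F)\xrightarrow{\ \alpha\ }R\Gamma(Y_0^*,\mathcal F)\xrightarrow{\ \beta\ }R\Gamma(\Omega,R\Psi\mathcal F).$$
Call $\mathcal F$ *clean* if $\beta\alpha$ is an isomorphism. Clean complexes form a triangulated subcategory. On it, $e=\alpha(\beta\alpha)^{-1}\beta$ is a natural idempotent endomorphism of $R\Gamma(Y_0^*,\mathcal F)$. Hecke correspondences prime to $\ell$ preserve $\Omega$, so they commute with $e$.

The complexes $j_!(\mathcal L_\eta/\varpi)$ and $Rj_*(\mathcal L_\eta/\varpi)$ are clean. Indeed, they are the direct images of the corresponding complexes on the toroidal compactification. Near $\Omega^{\rm tor}$, the latter are successive extensions of shifts of restrictions of $\mathcal L_\eta/\varpi$ to intersections of boundary divisors. These intersections are smooth over the base, so Lemma 2.3.1 applies to their nearby cycles.

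As $\widetilde K_p$ is pro-$p$, dévissage gives the same for $M\otimes\mathcal L_\eta$, with $M$ any finite $\Lambda$-module. The cone of $j_!\to Rj_*$, which computes boundary cohomology, is then clean too.

The natural map from the Borel–Serre compactification to $Y_0^*(\mathbf C)$ contracts a multiplicative component to a cusp at which the level subgroup is the $\ell$-torsion of the toric part. Such a cusp specialises into $\Omega$. So the map in (2) comes from a morphism whose source is supported at finitely many points specialising into $\Omega$. This source is clean, and $e=1$ on it.

Apply these constructions to $M=\Lambda/\mathfrak J$, for $\mathfrak J$ an open two-sided ideal. Morphisms between perfect $\Lambda$-complexes form the inverse limit of the finite groups of morphisms modulo $\mathfrak J$. We therefore obtain the idempotents over $\Lambda$, their compatibilities, and (2).

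Finally, $j_!(\mathcal L_\eta/\varpi)[d]$ lies in ${}^pD^{\le0}$ and $Rj_*(\mathcal L_\eta/\varpi)[d]$ lies in ${}^pD^{\ge0}$. The functor $R\Psi$ is perverse exact. By Artin vanishing on $\Omega$, the complex
$$eC_c\otimes_\Lambda\mathbf k=R\Gamma(\Omega,R\Psi j_!(\mathcal L_\eta/\varpi))$$
lies in degrees $\le d$, and the complex
$$eC\otimes_\Lambda\mathbf k=R\Gamma_c(\Omega,R\Psi Rj_*(\mathcal L_\eta/\varpi))$$
lies in degrees $\ge d$. Taking minimal complexes over the local ring $\Lambda$ gives (1). The proof of the last assertion is identical. ∎

## 3. Closed conditions on pseudodeformation spaces

We now introduce the two conditions from $p$-adic Hodge theory that will be propagated from classical points.

### 3.1. Generalities

For a finite set $\Theta$ of places outside $S$, let $\mathbf T_{m,\Theta}\subset\mathbf T_m$ be the subalgebra of operators at $\Theta$. Let $\mathfrak D_{m,\Theta}$ be the rigid generic fibre of its profinite completion $\widehat{\mathbf T}_{m,\Theta}$. This is a disjoint union of Stein spaces. It is covered by the affinoids $\{|\mathfrak a|\le|p|\}$, for ideals $\mathfrak a$ of finite index.

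Let $R$ be the product of the universal deformation rings of finitely many distinct $m$-dimensional residual determinants of $G_{F,S}$, and let $\mathfrak X$ be its generic fibre. The ring $R$ is Noetherian [Che], and $\mathbf T_m\to R$ has dense image by the Chebotarev theorem. So for large $\Theta$ the map $\widehat{\mathbf T}_{m,\Theta}\to R$ is surjective, and $\mathfrak X\to\mathfrak D_{m,\Theta}$ is a closed immersion.

Let $\mathfrak B$ be a rigid space. Consider a condition on pairs $(\rho,b)$, with $\rho$ a representation of $G_{F,S}$ and $b\in\mathfrak B$. Call it *closed* if it passes from $\rho$ to $\rho^{\rm ss}$, and defines a Zariski closed subset in every family of such pairs over a reduced affinoid.

**3.1.1. Lemma.** *A closed condition defines a Zariski closed subset of $\mathfrak X\times\mathfrak B$.*

*Proof.* Work in an affinoid open, and let $Y$ be an irreducible component of the Zariski closure of the locus in question. By [BCh, Lemma 7.8.11], there is a proper, surjective, generically finite map $Y'\to Y$ with $Y'$ reduced and irreducible, and a family of representations on $Y'$ with the given determinant whose fibres over a dense Zariski open set are semisimple. The condition holds on a Zariski closed subset of $Y'$ with dense image in $Y$, hence on all of $Y'$. Now semisimplify. ∎

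### 3.2. De Rham periods at one embedding

Let $\tau$ induce $v$, and put $F_{v,m}=F_v(\mu_{p^m})$. For a family $\rho$ over an affinoid algebra $\mathcal B$ and an integer $h\ge1$, let $\mathbf D_h(\rho)$ be the $\tau$-part of $D^+_{\rm dif}(\rho)/t^h$.

For large $m$ this is a finite projective $F_{v,m}\otimes_{F_v,\tau}\mathcal B$-module. It carries an operator $\nabla$ with $\nabla t=t(\nabla+1)$. Its formation is exact and commutes with base change [BCo, §4]. The eigenvalues of $-\nabla$ on $\mathbf D_1$ are the $\tau$-Sen weights.

Fix integers $h_1>\dots>h_n$, and $h>h_1-h_n$. For $\kappa\in\mathbf A^1$ consider the condition:

> **(A)** Each $h_i+\kappa$ is a $\tau$-Sen weight of $\rho$, and the kernel of $\nabla+h_n+\kappa$ on $\mathbf D_h(\rho)$ has rank at least $n$.

**3.2.1. Lemma.**

1. *Condition* (A) *is closed.*
2. *It holds if $\kappa\in\mathbf Z$, $\rho$ is de Rham at $v$, and $\mathrm{HT}_\tau(\rho)$ contains every $h_i+\kappa$.*
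3. *Let $\chi$ be a character of $\mathbf Z_p^\times$ with derivative $\kappa$. Suppose that $\rho=(\rho_1\otimes(\chi\circ\epsilon)^{-1})\oplus\rho_2$, where $\dim\rho_1=n$ and $\rho_2$ has no $\tau$-Sen weight in $\kappa+\mathbf Z$. If* (A) *holds, then $\rho_1$ is $\tau$-de Rham with weights $h_1,\dots,h_n$.*

*Proof.* The dimension of the kernel of an operator is upper semicontinuous, and does not decrease on passing to an associated graded space. This gives (1).

In (2), the $\tau$-part of $D^+_{\rm dif}$ has a basis $t^{-b}e_b$, with $\nabla e_b=0$ and $b$ running over $\mathrm{HT}_\tau(\rho)$. The $n$ vectors $t^{-h_n-\kappa}e_{h_i+\kappa}$ lie in the kernel and are independent modulo $t^h$.

In (3), the summand $\rho_2$ contributes to neither part of (A). So $(\rho_1,0)$ satisfies (A), and the $\tau$-Sen weights of $\rho_1$ are exactly the $h_i$. Then $\nabla+h_n$ is bijective on the $\tau$-part of $t^hD^+_{\rm dif}(\rho_1)$, so the $n$ solutions modulo $t^h$ lift. Multiplying by $t^{h_n}$ gives a full set of horizontal sections, which is Fontaine's criterion [Fon, §3]. ∎

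### 3.3. Weil–Deligne representations

Let $\varphi_b$, for $b\in\mathfrak B$, be semisimple representations of $W_{F_v}$ whose traces are analytic functions of $b$. Fix a bounded interval.

> **(B)** The representation $\rho|_{G_{F_v}}$ is de Rham, with weights in the fixed interval, and $\mathrm{WD}(\rho|_{G_{F_v}})^{\rm ss}\cong\varphi_b$.

This condition is closed by [BCo, Théorèmes B and C]. They show that the de Rham locus with bounded weights is Zariski closed, and that on it, after a finite extension of $F_v$, the module $D_{\rm st}$ is locally free and compatible with specialisation.

## 4. Some local representation theory

Cohomology with Banach coefficients need not be separated, so we begin with a functional calculus for non-separated quotients. We then construct the coefficient systems used to shift degrees.

### 4.1. Quotients of Banach spaces

A *Banach quotient* is a vector space presented as $Z/B$, where $B\to Z$ is a continuous injection of Banach spaces. A *morphism* $Z/B\to Z'/B'$ is a linear map that has a continuous linear lift $Z\to Z'$.

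By the closed graph theorem, a continuous map from a Banach space to $Z'$ with image in $B'$ is continuous as a map to $B'$. Since $E$ is discretely valued, continuous surjections of Banach spaces split. It follows that the inverse of a bijective morphism is a morphism. So are the connecting maps of a short exact sequence of complexes of Banach spaces.

Let $\mathbf B$ be a finitely generated, flat, commutative $\mathcal O$-algebra, with $p$-adic completion $\widehat{\mathbf B}$. Call an action of $\mathbf B$ on $Z/B$ *bounded* if a set of generators has lifts of norm $\le1$ on both $Z$ and $B$.

**4.1.1. Lemma.** *A bounded action extends canonically to $\widehat{\mathbf B}[1/p]$. The extension is compatible with homomorphisms $\mathbf B'\to\mathbf B$, and $\mathbf B$-linear morphisms between bounded actions are $\widehat{\mathbf B}$-linear.*

*Proof.* Write $\mathbf B=\mathbf F/I$, where $\mathbf F$ is a free associative algebra on finitely many generators. The chosen lifts define an action of $\widehat{\mathbf F}$ on $Z$ and on $B$.

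The two-sided ideal $I$ is finitely generated, and each generator maps $Z$ continuously to $B$. So $I$ gives a bounded family of maps $Z\to B$, and $\widehat I$ maps $Z$ into $B$. Thus $\widehat{\mathbf B}=\widehat{\mathbf F}/\widehat I$ acts on $Z/B$.

Let $\phi$ lift a $\mathbf B$-linear morphism. For a generator $u$, the map $\phi u-u\phi\colon Z\to B'$ is continuous. By telescoping, these maps form a bounded family as $u$ runs over $\mathbf F$. Hence $\phi u-u\phi$ has image in $B'$ for every $u\in\widehat{\mathbf F}$. Taking $\phi=1$ shows that the action is independent of the lifts. Taking polynomials in the given lifts as lifts for generators of $\mathbf B'$ gives the remaining assertion. ∎

### 4.2. Unipotent cohomology

We need Lazard's comparison [Laz] at the level of complexes. Let $Q=L\ltimes U_Q$ be a parabolic subgroup of $G$ or $\widetilde G$.

**4.2.1. Lemma.** *Let $W$ be an analytic representation of an open compact subgroup of $Q(\mathbf Q_p)$. For small enough $K_Q=K_L\ltimes K_U$, there are $K_Q$-equivariant maps of complexes of Banach spaces*
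$$W\longrightarrow\mathcal I^\bullet\longleftarrow C^\bullet(\mathfrak u_Q,W),$$
*with $K_U$ acting trivially on the right. The first is a quasi-isomorphism. For every arithmetic subgroup $\Gamma\subset U_Q(\mathbf Q)\cap K_U$, the induced map $H^*(\mathfrak u_Q,W)\to H^*(\Gamma,W)$ is bijective.*

*Proof.* Choose a $K_L$-stable Lie lattice $\mathfrak u_0\subset\operatorname{Lie}U_Q(\mathbf Q_p)$ acting on $W$ with norm $\le1$. Let $\mathcal U$ be obtained from its enveloping algebra by completing $p$-adically and inverting $p$. If $K_U\subset\exp(p^2\mathfrak u_0)$, then $K_U\subset\mathcal U^\times$.

Let $\mathcal I^\bullet$ be the complex of continuous linear maps to $W$ from the standard resolution $\mathcal U\otimes\wedge^\bullet\mathfrak u_0$ of $\mathbf Q_p$. Its subcomplex of $\mathcal U$-linear maps is $C^\bullet(\mathfrak u_Q,W)$.

It remains to see that $\mathcal U\otimes^{\mathbf L}_{\mathbf Z[\Gamma]}\mathbf Z=\mathbf Q_p$. Let $\gamma\in\Gamma$ be primitive and central. In $\mathcal U$, the element $\gamma-1$ is a unit times the central non-zero-divisor $\log\gamma$. The quotient by it is the analogous algebra for $\Gamma/\langle\gamma\rangle$. We conclude by induction. ∎

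### 4.3. Banach bundles on the flag variety

Fix a non-empty set of $p$-adic places of $F^+$. We denote the corresponding factors of groups and Lie algebras by a prime, and put $d'=\dim\mathfrak u'$. Let $\bar{\mathfrak u}'$ be the opposite nilradical. We view a character $\chi$ of $\mathbf Z_p^\times$ as a character of $K'\subset G'(\mathbf Q_p)$ through the norm of the determinant. If $\chi$ has derivative $s$, the Lie algebra acts by $s\cdot\mathrm{tr}$, where $\mathrm{tr}$ is the sum of the traces on the $\mathfrak g_\tau$.

The pairing $\mathrm{tr}[z,X]$ on $\bar{\mathfrak u}'\times\mathfrak u'$ is perfect. Choose a basis $X_j$ of $\mathfrak u'$, and use the coordinates $z_j=\mathrm{tr}[z,X_j]$ on $\bar{\mathfrak u}'$, which we identify with the big cell in $P'\backslash\widetilde G'$. For $I\subset\{1,\dots,d'\}$ put
$$B_I=\{z: |z_j|\le1\text{ for all }j,\ \ |z_j|=1\text{ for }j\in I\}.$$

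Let $N$ be an analytic representation of $K'$. For large $r$, the action of the $r$-th congruence subgroup extends to the corresponding affinoid group $\mathbb G_r$. Let $B$ be one of the $B_I$, or a polydisc about the origin. Define $N(B)$ to be the space of rigid analytic functions
$$f\colon\mathbb G_rU'\exp(B)\to N,\qquad f(mux)=mf(x).$$
Thus $N(B)\cong N\widehat\otimes\mathcal O(B)$. Right translation makes it an analytic representation of any small enough $\widetilde K'$. Since $\mathrm{Ad}(\exp z)X=X+[z,X]+\frac12[z,[z,X]]$, an element $X\in\mathfrak u'$ acts by
$$(Xf)(z)=[z,X]\cdot f(z)+\tfrac12\,\partial_{[z,[z,X]]}f(z).\tag{$*$}$$

**4.3.1. Proposition.** *Let $W$ be an analytic representation of $K'$, and let $0\le q<d'$. For small enough $\widetilde K'$, there is an analytic representation $M$ with a closed subrepresentation $Z$ such that*
$$C^\bullet(\mathfrak u',M)\simeq0,\qquad C^\bullet(\mathfrak u',Z)\simeq W^\sharp[q-d'],$$
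*through quasi-isomorphisms of complexes of analytic representations of $\widetilde K'\cap G'$. We may arrange either of the following.*

- (a) *$W^\sharp=W\otimes\chi$, where $\chi$ is any prescribed character whose derivative $s$ is larger in absolute value than a constant depending on $W$. In this case $M$ is a finite sum of spaces $N(B_I)$, with $N=W\otimes\chi\otimes\det\mathfrak u'$.*
- (b) *$W^\sharp$ has $W$ as a direct summand.*

*Proof.* In case (a) put $M_I=N(B_I)$. By $(*)$, the element $X_j$ acts on $M_I$ as $sz_j$ plus an operator whose norm is bounded independently of $\chi$. We take $|s|$ larger than this bound.

In case (b), first fix $\chi$ as above for the trivial representation. Put
$$N=(W\otimes\chi^{-1}\otimes\det\mathfrak u')(p^bB_\emptyset),\qquad M_I=N\widehat\otimes\chi(B_I).$$
By $(*)$, the norm of $X_j$ on $N$ tends to $0$ as $b\to\infty$. We take $b$ large.

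In both cases $M_I=N\widehat\otimes\mathcal O(B_I)$, and $s^{-1}X_j\equiv z_j\bmod\varpi$ on the unit ball. The Koszul complex of the commuting operators $s^{-1}X_j$ on this ball reduces modulo $\varpi$ to that of the $z_j$ on a free $\mathbf k[z,z_I^{-1}]$-module. By completeness, $C^\bullet(\mathfrak u',M_I)$ is acyclic for $I\ne\emptyset$.

For $I=\emptyset$, the same argument shows that the inclusion of the constant functions in top degree is a quasi-isomorphism
$$W^\sharp[-d']\to C^\bullet(\mathfrak u',M_\emptyset).$$
In case (a), $W^\sharp=W\otimes\chi$. In case (b), $W^\sharp=W\widehat\otimes\mathcal O(p^bB_\emptyset)$, which has the summand $W$.

Put $M^i=\bigoplus_{|I|=i+1}M_I$. The Čech complex
$$0\to M_\emptyset\to M^0\to\dots\to M^{d'-1}$$
is exact with closed images, as one checks on Laurent monomials. Take $M=M^q$, and let $Z$ be the image of the preceding term. All the $M^i$ are $\mathfrak u'$-acyclic in every degree, so $C^\bullet(\mathfrak u',Z)\simeq C^\bullet(\mathfrak u',M_\emptyset)[q]$. ∎

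### 4.4. Approximation by algebraic representations

Here we use all the $p$-adic places.

**4.4.1. Lemma.** *Let $M$ be as in Proposition 4.3.1(a), for $W=V_{\lambda,\tau}\otimes W_0$ with $\mathfrak g_\tau W_0=0$. For small enough $\widetilde K_p$, there is an analytic representation $\mathcal A$ with a continuous equivariant endomorphism $\kappa$ such that:*

1. *The continuous equivariant maps $M\to\mathcal A^{\kappa=s}$ have no common kernel.*
2. *$\mathcal A$ has a dense subspace which is a sum of irreducible algebraic representations $\widetilde V$. On each, $\kappa$ acts by an integer $k$, and the $\tau$-component of the $G$-module $H^d(\mathfrak u,\widetilde V)$ is $V_\lambda\otimes\det^k$.*

*Proof.* Let $B^\flat$ be the polydisc $|z_j-1|\le|p|$, which lies in every $B_I$. For large $r$, consider the affinoid
$$\mathbb G_r\times B^\flat\subset G\times\bar{\mathfrak u}\subset U\backslash\widetilde G.$$
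It is stable under right translation by a small $\widetilde K_p$.

Let $\mathcal A_0\subset\mathcal O(G\times\bar{\mathfrak u})$ consist of the regular functions whose restrictions to the left orbits of the factor $\mathrm{SL}_{n,\tau}$ are matrix coefficients of $V_\lambda$. Let $\mathcal A$ be its closure in $\mathcal O(\mathbb G_r\times B^\flat)$.

The complement of $G\times\bar{\mathfrak u}$ in $U\backslash\widetilde G$ is the zero locus of a function $\Delta$ that restricts to a character of $G$. On our affinoid $\Delta^{p^i}\to1$. So $\mathcal A_1=\mathcal A_0\cap\mathcal O(U\backslash\widetilde G)$ is dense in $\mathcal A$. In particular $\mathcal A$ is stable under $\widetilde K_p$.

Now $\mathcal O(U\backslash\widetilde G)=\bigoplus\widetilde V\otimes(\widetilde V_U)^\vee$, where $\widetilde V_U=H^d(\mathfrak u,\widetilde V)\otimes\det\mathfrak u$ is the space of coinvariants. The subspace $\mathcal A_1$ is the sum of the terms with $\widetilde V$ as in (2).

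Let $\zeta$ be the derivative of left translation along $1\in\mathfrak g_\tau$, and let $\zeta_0$ be the scalar by which $1\in\mathfrak g_\tau$ acts on $V_{\lambda,\tau}\otimes\det\mathfrak u$. Then $\kappa=(\zeta-\zeta_0)/n$ satisfies (2).

A continuous linear form $\xi$ on $N$ gives an equivariant map $f\mapsto\xi\circ f$ from $N(B_I)$ to $\mathcal O(\mathbb G_r\times B^\flat)$. By analytic continuation, these maps have no common kernel. Since $\mathfrak g_\tau W_0=0$, the function $(m,z)\mapsto\xi(mf(z))$ is a finite sum of products of a matrix coefficient of $V_{\lambda,\tau}$, an analytic function of $\det m_\tau$, and an analytic function independent of $m_\tau$. It therefore lies in $\mathcal A$, and $\kappa$ acts on it by $s$. ∎

## 5. Local-global compatibility for Betti cohomology

We prove a statement about the support of cohomology, by induction on $n$. The inductive hypothesis handles the boundary of $X_K$, and the results of §§2–4 handle interior cohomology.

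We treat two cases together. *Case A* is the setting of Theorem 1.2.1. *Case B* is that of Theorem 1.2.2, where the Bernstein centre at $\bar v$ also acts.

### 5.1. Analytic Hecke operators

Let $\mathfrak B$ be a point in case A, and the analytification of the Bernstein variety of $G$ at $\bar v$ in case B. Put
$$\mathcal R=\varinjlim_\Theta\mathcal O(\mathfrak D_{n,\Theta}\times\mathfrak B).$$
A *point* is a pair $x=(\psi,b)$, with $\psi\colon\mathbf T_n\to\overline{\mathbf Z}_p$ and $b\in\mathfrak B$. Elements of $\mathcal R$ can be evaluated at points. We define $\mathcal R_L$ in the same way for Levi subgroups $L\subset G$.

Let $H$ be the cohomology, with or without compact supports, of $X_K$ or of a locally closed union of boundary strata. We allow as coefficients a bounded complex of analytic representations, assumed algebraic at $\bar v$ in case B. Then $H$ is computed from a finite free $\mathcal O[[K_p]]$-complex $C_K$, so it is a Banach quotient.

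Let $\mathfrak J\subset\mathcal O[[K_p]]$ be a proper open two-sided ideal acting on the coefficients with norm $\le|p|$. The elements of $\mathbf T_{n,\Theta}$ represented by chain maps with entries in $\mathfrak J$ form an ideal $\mathfrak a$ of finite index. The action of $\mathbf T_{n,\Theta}[\mathfrak a/p]$ on $H$ is bounded. It remains so if we adjoin small multiples of finitely many further commuting morphisms, such as generators of the Bernstein centre at the given level.

Lemma 4.1.1 now makes $H$ an $\mathcal R$-module, in such a way that *every Hecke-equivariant morphism is $\mathcal R$-linear*. For a subquotient $H'$ of such a module, put
$$\operatorname{Supp}H'=\{x: f(x)=0\text{ for all }f\in\operatorname{Ann}_{\mathcal R}H'\}.$$
In an exact sequence, the support of each term lies in the union of the supports of its neighbours.

**5.1.1. Lemma.**

1. *If $x$ has an eigenvector in a filtered colimit of such modules, it lies in the support of one of them.*
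2. *If $(\psi,b)\in\operatorname{Supp}H^*_{(c)}(X_K,W)$, then $r_\psi$ exists.*
3. *Let $H$ be an $\mathcal R_L$-module, regarded as an $\mathcal R$-module by the Satake transform. Every point of its support for $G$ is the image of a point of its support for $L$.*

*Proof.* (1) The kernel of evaluation at $x$ is generated by Hecke operators, since our spaces are Stein. So each $f\in\mathcal R$ acts on the eigenvector by $f(x)$.

(2) Let $\mathbb T$ be the closure of the image of $\mathbf T_n$ in the ring of derived endomorphisms of $C_K$. Apply [Sch, Theorem 5.4.1] at all levels at $p$, using Poincaré duality for compact supports. In the limit we obtain a determinant of $G_{F,S}$ valued in a quotient $R$ of $\mathbb T$ by a closed nilpotent ideal. As in §3.1, the map $\widehat{\mathbf T}_{n,\Theta}\to R$ is surjective for large $\Theta$.

The actions of $\widehat{\mathbf T}_{n,\Theta}$ through $\mathbb T$ and through $\mathcal R$ are given by the same convergent series of chain maps. So the kernel of this surjection acts nilpotently, and $\psi$ kills it. This holds for all large $\Theta$, so $\psi$ extends to a continuous character of $R$.

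(3) The map from the parameter space of $L$ to that of $G$ is finite. Both spaces are normal, and each component maps onto a component. Suppose that no point above $x$ is in the support. The fibre above $x$ is an inverse limit of finite sets, so for some $\Theta$ there is $f\in\operatorname{Ann}_{\mathcal R_L}H$ with no zero on that fibre. Its norm lies in $\operatorname{Ann}_{\mathcal R}H$ and does not vanish at $x$. ∎

Restriction to a smaller level is injective. We may therefore shrink $K$ when bounding supports.

### 5.2. Formulating local-global compatibility

In case B, a point $b\in\mathfrak B$ gives for each $v\mid\bar v$ a semisimple representation $\varphi_b$ of $W_{F_v}$, by $\mathrm{rec}^T$.

**5.2.1. Proposition.**

- (A) *Let $W$ be an analytic representation killed by $\mathfrak g_\tau$. If $\psi\in\operatorname{Supp}H^*_{(c)}(X_K,V_{\lambda,\tau}\otimes W)$, then $r_\psi$ is $\tau$-de Rham with weights $\lambda_i+n-i$.*
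- (B) *Let $\bar v$ and $V$ be as in Theorem 1.2.2, and let $W$ be an analytic representation of $K_p^{\bar v}$. If $(\psi,b)\in\operatorname{Supp}H^*_{(c)}(X_K,V\otimes W)$, then $\mathrm{WD}(r_\psi|_{G_{F_v}})^{\rm ss}\cong\varphi_b$ for $v\mid\bar v$.*

In (B), the representation $r_\psi|_{G_{F_v}}$ is de Rham by (A). Theorems 1.2.1 and 1.2.2 follow from the proposition and Lemma 5.1.1(1).

*Deduction of Theorem 1.1.1.* Compose $F$ with an imaginary and a real quadratic field, both split at $p$ and each ramified at a new prime. By cyclic base change we may work over the compositum, where $\pi$ is still cuspidal. Every $p$-adic place then satisfies the hypotheses of Theorem 1.2.2. Since $\pi^\infty$ embeds in cohomology with algebraic coefficients, both theorems apply. ∎

*Proof of Corollary 1.2.3.* In (1) the eigenspace is an admissible Banach representation of $K_p^v$, so it has a non-zero locally analytic vector. Taking such vectors is exact on admissible representations [ST, Theorem 7.1]. So we may apply Theorem 1.2.1 with coefficients $V\otimes C^{\rm la}(K_p^v,E)$.

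In (2) the localisation of $C_K$ can be represented in degrees $\ge i$. Its $H^i$ is then the kernel of a matrix acting on tuples of elements of the coefficient module. The entries of the given vector lie in $V_{\lambda,\tau}\otimes W$, where $W$ is a finite sum of copies of $C^{\rm la}(K_p,E)^{\mathfrak g_\tau}$. So $\psi$ is classical at $\tau$. ∎

### 5.3. Boundary cohomology

The space $X^Q$ of a parabolic $Q=LU_Q$ is a bundle of compact nilmanifolds over $X^L$. At small level, pullback and Lemma 4.2.1 give isomorphisms of Banach quotients
$$H^*_{(c)}(X^L_{K_L},C^\bullet(\mathfrak u_Q,W))\cong H^*_{(c)}(X^Q_{K_Q},W).\tag{$**$}$$
They are compatible with forgetting supports.

A boundary stratum is a finite union of such spaces $X^Q_{K_Q}$, with conjugated coefficients. Spherical Hecke operators act on each through the unnormalised Satake transform [NT, §3].

In case B, the cohomology of the stratum at infinite level at $\bar v$ is induced from $Q_{\bar v}$. By $(**)$, an open subgroup of $U_{Q,\bar v}$ acts trivially on the inducing representation, and hence so does the whole unipotent radical. Thus the Bernstein centre also acts through that of $L$.

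**5.3.1. Lemma.** *Assume Proposition 5.2.1 in ranks less than $n$. Then its conclusions hold on the support of the cohomology of the boundary of $X_K$.*

*Proof.* By excision, $(**)$ and Lemma 5.1.1(3), it suffices to consider the image $x$ of a point $(x_1,\dots,x_t)$ in the support of
$$H^*_c(X^L,C^\bullet(\mathfrak u_Q,V\otimes W)).$$
Here $L=\prod_a\mathrm{Res}_{F/\mathbf Q}\mathrm{GL}_{n_a}$ is a proper Levi subgroup, and $V=V_{\lambda,\tau}$ in case A.

In case A the coefficient complex is $C^\bullet(\mathfrak u_{Q,\tau},V)\otimes C^\bullet(\mathfrak u_Q^\tau,W)$, where $\mathfrak u_Q^\tau$ is the sum of the factors away from $\tau$. By Kostant's theorem, the first factor is quasi-isomorphic to a sum of shifts of the representations of $L$ with highest weights $w\cdot\lambda$. The terms of the second are killed by the $\tau$-part of $\operatorname{Lie}L$. So we may take the coefficients to be $V_{w\cdot\lambda}\otimes W_1$, with $W_1$ killed by that Lie algebra. In case B we apply Kostant's theorem at $\bar v$ in the same way.

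Fix $a$. Computing cohomology first along the other factors of $X^L$ gives a bounded complex of coefficient systems for $\mathrm{GL}_{n_a}$. Its terms are finite sums of copies of the given coefficients. So the inductive hypothesis applies to $x_a$. Finally,
$$r_x=\bigoplus_a r_{x_a}\otimes\epsilon^{-(n_{a+1}+\dots+n_t)}.$$
In case A this is $\tau$-de Rham with weights $(w\cdot\lambda)_i+n-i$, which are a permutation of the $\lambda_i+n-i$. In case B the same formula, with $|\cdot|$ in place of $\epsilon$, describes $\varphi_b$. ∎

### 5.4. The degree shifting argument

For an $n$-dimensional Galois representation $r$, put
$$\tilde r=r\epsilon^{-n}\oplus r^{c,\vee}\epsilon^{1-n}\quad(F\ne F^+),\qquad\tilde r=r\epsilon^{-1}\oplus1\oplus r^\vee\epsilon\quad(F=F^+).$$
Let $\tilde n=\dim\tilde r$, and write the first summand as $r\epsilon^{-a}$.

The algebra $\mathbf T_{\tilde n}$ acts on the cohomology of $\widetilde X$ by unramified transfer. The Satake transform $\mathcal S$ for $P$ corresponds to $r\mapsto\tilde r$ [Sch, §5]. Define $\widetilde{\mathcal R}$ as in §5.1, using $\mathbf T_{\tilde n}$ and, in case B, the Bernstein variety of $\widetilde G$ at $\bar v$. On the components of that variety coming from $G$, the same formulae define parameters $\tilde\varphi_b$. We only use functions that vanish on the other components.

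**5.4.1.** We recall what is known in the self-dual case. Let $\widetilde V$ be an irreducible algebraic representation. The Hecke action on $\mathsf H^d_!(\widetilde V)$ is semisimple, and its eigensystems come from the discrete spectrum. We call them *classical points of weight $\widetilde V$*.

By [Art, Mok, CH, Car], each has an $\tilde n$-dimensional Galois representation. It is de Rham, with weights given by the infinitesimal character of $\widetilde V$. In case B, on the components coming from $G$, its semisimplified Weil–Deligne representation is $\tilde\varphi_b$. For $\mathrm{Sp}_{2n}$ this also uses that the members of an Arthur packet have the extended cuspidal support prescribed by the parameter [Mœ, Proposition 4.1].

If the $\tau$-component of $H^d(\mathfrak u,\widetilde V)$ is $V_\lambda\otimes\det^k$, then the $\tau$-weights include the numbers $h_i+k$, where
$$h_i=\lambda_i+n-i+a.$$
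To see this, let $\mu$ be the highest weight of $\widetilde V$ at $\tau$. In the unitary case $\lambda_i+k=\mu_{n+i}-n$, and the weights are $\mu_j+2n-j$. In the symplectic case $\lambda_i+k=-\mu_{n+1-i}-n-1$, and the weights are $0$ and $\pm(\mu_j+n+1-j)$.

**5.4.2. Lemma.** *Let $\mathcal A$ be an analytic representation of $\widetilde K_p$, with a continuous equivariant endomorphism $\kappa$. Suppose that $\mathcal A$ has a dense subspace which is a sum of algebraic representations $\widetilde V$, on each of which $\kappa$ acts by a scalar $k$. Suppose that the maps $M\to\mathcal A^{\kappa=s}$ have no common kernel.*

*Let $f$ be a function on $\mathfrak D_{\tilde n,\Theta}\times\mathbf A^1$ that vanishes at $(y,k)$, for each such $(\widetilde V,k)$ and each classical point $y$ of weight $\widetilde V$. Then $f(\cdot,s)$ kills $e\mathsf H^d_!(M)$. In case B the same holds with the Bernstein variety as a further factor.*

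*Proof.* By Theorem 2.2.1(1), $e\mathsf H^d(\mathcal A)$ is a closed subspace of a finite power of $\mathcal A$. So $f(\cdot,\kappa)$ acts on it continuously. Also $e\mathsf H^d_c(\mathcal A)$ is a quotient of a finite power of $\mathcal A$. Hence the images of the groups $e\mathsf H^d_!(\widetilde V)$ span a dense subspace of $e\mathsf H^d_!(\mathcal A)$. By semisimplicity $f$ kills these groups, so it kills $e\mathsf H^d_!(\mathcal A)$.

The space $e\mathsf H^d(M)$ lies in a finite power of $M$. So the induced maps $e\mathsf H^d_!(M)\to e\mathsf H^d_!(\mathcal A)^{\kappa=s}$ have no common kernel. ∎

**5.4.3. Lemma.** *Let $Z\subset M$ be analytic representations with $C^\bullet(\mathfrak u,M)\simeq0$. Let $\widetilde K_p$ be small, and put $K=\widetilde K\cap G(\mathbf A^\infty)$. If $f\in\widetilde{\mathcal R}$ kills $e\mathsf H^d_!(M)$, then $\mathcal S(f)$ kills $H^d_!(X_K,C^\bullet(\mathfrak u,Z)\otimes\mathcal L_\eta)$.*

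*Proof.* Let $\partial_0$ be the part of the Siegel stratum represented by adeles that are trivial at $\ell$ and at $S$, except at $\bar v$ in case B. By $(**)$ we have $H^*_c(\partial_0,M\otimes\mathcal L_\eta)=0$, and it suffices to show that $f$ kills the image of
$$H^d_c(\partial_0,Z\otimes\mathcal L_\eta)\to\mathsf H^d_\partial(Z)\to H^d(\partial_0,Z\otimes\mathcal L_\eta).$$

Take a class in the first group. Its image in the second is fixed by $e$. Since $e\mathsf H^{d+1}_c(Z)=0$, that image is the restriction of some $y\in e\mathsf H^d(Z)$.

The image of $y$ in $e\mathsf H^d(M)$ restricts to zero on the boundary, because $H^d_c(\partial_0,M\otimes\mathcal L_\eta)=0$. So it lies in $e\mathsf H^d_!(M)$, and $f$ kills it. Since $e\mathsf H^{d-1}(M/Z)=0$, the map $e\mathsf H^d(Z)\to e\mathsf H^d(M)$ is injective. Hence $fy=0$. ∎

### 5.5. Finishing the proof of Proposition 5.2.1

We use induction on $n$. For $n=1$ there is no boundary. By Lemma 5.3.1 it suffices to treat a point $x$ in the support of $H^i_!$, with $0\le i\le d-1$. Put $r=r_\psi$. Choose $\ell$ and $\eta$ as in §2.1, and discard the Hecke operators at $\ell$.

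Let $\chi$ be an even character of $\mathbf Z_p^\times$. Then $\chi\eta$ extends to a character of $\mathbf Q^\times\backslash\mathbf A^{\infty,\times}$. Multiplication by its inverse, composed with $N_{F/\mathbf Q}\circ\det$, identifies our cohomology with that of the coefficients twisted by $\chi\otimes\mathcal L_\eta$. It carries $x$ to a point $x_\chi$ of the new support, with Galois representation
$$r_\chi=r\otimes\xi\otimes(\chi\circ\epsilon)^{-1}.$$
Here $\xi$ has finite order and is unramified at $p$.

*Case A.* Choose $\chi$ with derivative $s$ so large that Proposition 4.3.1(a) applies to $V_{\lambda,\tau}\otimes W$. The $\tau$-Sen weights of the summands of $\tilde r_\chi$ other than the first are either $0$ or lie in $-s+\Sigma$, for a finite set $\Sigma$ independent of $\chi$. Excluding countably many $s$, we may assume that none of them lies in $s+\mathbf Z$.

Apply Proposition 4.3.1(a), at all $p$-adic places and with $q=i$, and then Lemma 4.4.1. We obtain $Z\subset M$ and $\mathcal A$. Fix a small enough level $\widetilde K$. Then
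$$H^d_!(X_K,C^\bullet(\mathfrak u,Z)\otimes\mathcal L_\eta)\cong H^i_!(X_K,V_{\lambda,\tau}\otimes W\otimes\chi\otimes\mathcal L_\eta),$$
and $x_\chi$ is in the support of this module.

As $\widetilde K_p$ is pro-$p$, the classical points of this level, of all weights, have finitely many residual determinants. Let $\mathfrak X$ be the space of §3.1 for these and for that of $\tilde r_\chi$, with ramification allowed at $\ell$. By Lemmas 3.1.1 and 3.2.1, condition (A) defines a Zariski closed subset
$$\mathfrak Y\subset\mathfrak X\times\mathbf A^1\subset\mathfrak D_{\tilde n,\Theta}\times\mathbf A^1$$
for large $\Theta$. By 5.4.1 and Lemma 3.2.1(2), it contains all the pairs $(y,k)$ in Lemma 5.4.2.

Let $f$ vanish on $\mathfrak Y$. By Lemmas 5.4.2 and 5.4.3, the element $\mathcal S(f(\cdot,s))$ kills the module above. Hence $f(\tilde r_\chi,s)=0$. A closed analytic subset of a Stein space is cut out by global functions, so $(\tilde r_\chi,s)\in\mathfrak Y$.

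By Lemma 3.2.1(3), $r\otimes\xi\epsilon^{-a}$ is $\tau$-de Rham with weights $h_1,\dots,h_n$. This proves (A).

*Case B.* Let $d_{\bar v}=\dim\mathfrak u_{\bar v}$, and $d'=d-d_{\bar v}$. The hypothesis on $\bar v$ says that $d_{\bar v}\le d'$. Put
$$(j,q)=(d_{\bar v},\,i)\ \text{ if }i<d',\qquad(j,q)=(0,\,i-d_{\bar v})\ \text{ if }i\ge d'.$$
In both cases $0\le q<d'$ and $i+j+(d'-q)=d$.

Take $\chi(z)=z^k$, with $k$ even, very negative if $j=d_{\bar v}$ and very positive if $j=0$. The $\bar v$-part of $V\otimes\chi$ is then $H^j(\mathfrak u_{\bar v},\widetilde V)$, for an irreducible algebraic representation $\widetilde V$ of $\widetilde G_{\bar v}$. Placed in degree $j$, it is a direct summand of $C^\bullet(\mathfrak u_{\bar v},\widetilde V)$.

Apply Proposition 4.3.1(b) to $W\otimes\chi$ at the places other than $\bar v$, obtaining $Z'\subset M'$. Put $Z=\widetilde V\otimes Z'$ and $M=\widetilde V\otimes M'$. Then $x_\chi$ lies in the support of $H^d_!(X_K,C^\bullet(\mathfrak u,Z)\otimes\mathcal L_\eta)$.

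Let $\widetilde{\mathbb G}'$ be an affinoid congruence subgroup of $\widetilde G'$ acting on $M'$, and take $\widetilde K'$ inside it. Put $\mathcal A=\widetilde V\otimes\mathcal O(\widetilde{\mathbb G}')$ and $\kappa=0$. Regular functions are dense in $\mathcal O(\widetilde{\mathbb G}')$, and matrix coefficients give maps $M\to\mathcal A$ with no common kernel. So Lemma 5.4.2 applies.

All the classical points concerned have weight $\widetilde V$ at $\bar v$, and so satisfy condition (B) for a fixed interval. The argument of case A, with (B) in place of (A), gives
$$\mathrm{WD}(\tilde r_\chi|_{G_{F_v}})^{\rm ss}\cong\tilde\varphi_{b_\chi},$$
where $b_\chi$ is the Bernstein coordinate of $x_\chi$.

On each side, the first summand is a representation independent of $k$, twisted by $|\cdot|^{-k}$. The other summands are twisted by $|\cdot|^{k}$ or are trivial. For large $|k|$, the $p$-adic valuations of the Frobenius eigenvalues separate the first summand from the others. Removing the twist gives $\mathrm{WD}(r|_{G_{F_v}})^{\rm ss}\cong\varphi_b$. ∎
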